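\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}[definition]{Question}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{conjecture}[definition]{Conjecture}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Val}{\mathrm{val}}
\newcommand{\bj}{\mathbf{j}}

\title{On the two families conjecture and matrix multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Can an abelian group of order $n^{2+o(1)}$ contain $n$ pairs of sets $A_i,B_i$, with $|A_i+B_i|=|A_i||B_i|\ge n^{2-o(1)}$, such that no $A_j+B_j$ meets any $A_i+B_k$ with $i\ne k$? Cohn, Kleinberg, Szegedy, and Umans conjectured in 2005 that it can, and showed that this would give $\omega=2$. Their conjecture was known to fail in groups of bounded exponent. Pratt showed that it fails in all abelian groups under a hypothesis on skew corner-free sets, but that hypothesis turned out to be false.

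We disprove the conjecture unconditionally. More precisely, there is an absolute constant $c>0$ such that no simultaneous double product property construction, in any finite abelian group, proves $\omega<2+c$. The proof uses entropy. We also show that Pratt's weakest conjecture, on equilateral trapezoid-free triples in $\Z_n$, is false.
\end{abstract}

\section{Introduction}

Let $\omega$ be the infimum of those $\tau$ for which $O(n^\tau)$ arithmetic operations suffice to multiply two complex $n\times n$ matrices. It is not known whether $\omega=2$; a recent preprint of OpenAI \cite{Ope26} gives $\omega\le 9/4$.

Working in the group--theoretic framework of Cohn and Umans \cite{CU03}, Cohn, Kleinberg, Szegedy, and Umans \cite{CKSU05} made two conjectures, each of which implies that $\omega=2$. Both ask for special kinds of \emph{simultaneous triple product property} (STPP) constructions in abelian groups. The first, on strong uniquely solvable puzzles, fell with the solution of the cap set problem: Blasiak et al.\ \cite{BCC17} proved that STPP constructions in abelian groups of bounded exponent cannot give $\omega=2$. The second, the \emph{two families conjecture}, allows an arbitrary abelian group. The method of \cite{BCC17} does not reach it, because that method needs a power saving for tricolored sum-free sets, and Behrend's construction \cite{Beh46} shows that there is no such saving in $\Z_n$. In this paper we disprove the second conjecture.

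\subsection{The two families problem}

The conjecture concerns the following condition. It is \cite[Definition 4.1]{CKSU05}, written additively and with each $B_i$ replaced by $-B_i$.

\begin{definition}\label{def:sdpp}
Pairs $(A_i,B_i)_{i=1}^n$ of subsets of a finite abelian group $G$ have the \emph{simultaneous double product property} (SDPP) if
\begin{enumerate}
\item $|A_i+B_i|=|A_i||B_i|$ for every $i$, and
\item $(A_i+B_k)\cap(A_j+B_j)=\emptyset$ for all $i,j,k$ with $i\ne k$.
\end{enumerate}
\end{definition}

By \cite[Theorem 4.4]{CKSU05}, every such family satisfies
\begin{equation}\label{eq:cksu}
\sum_{i=1}^n(|A_i||B_i|)^{\omega/2}\le |G|^{3/2}.
\end{equation}
Thus $\omega=2$ would follow from the next statement.

\begin{conjecture}[{\cite[Conjecture 4.7]{CKSU05}}]\label{conj:two}
There are SDPP families with an arbitrarily large number $n$ of pairs, in abelian groups of order $n^{2+o(1)}$, such that $|A_i||B_i|\ge n^{2-o(1)}$ for every $i$.
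\end{conjecture}

The closest earlier work is that of Pratt \cite{Pra24}. He proved that Conjecture~\ref{conj:two} is false \emph{provided} that, for some $\varepsilon>0$, every subset of $[n]^2$ with no skew corner $(x,y),(x,y+d),(x+d,y')$, $d\neq 0$, has size $O(n^{4/3-\varepsilon})$ \cite[Theorem 1.4]{Pra24}. Pohoata and Zakharov \cite{PZ24} then found skew corner-free sets of size $\Omega(n^{5/4})$, and Beker \cite{Bek24} found ones of size $n^{2-o(1)}$, so this hypothesis fails. In particular, the upper bounds for skew corner-free sets in \cite{Bek24,Mil24,JLO25} cannot be improved to a power saving.

Our main result is that Pratt's conclusion holds with no hypothesis.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that every SDPP family $(A_i,B_i)_{i=1}^n$ in every finite abelian group $G$ satisfies
\[\sum_{i=1}^n(|A_i||B_i|)^{1+c}\le |G|^{3/2}.\]
Consequently Conjecture~\ref{conj:two} is false, and \eqref{eq:cksu} cannot prove any bound on $\omega$ smaller than $2+2c$.
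\end{theorem}

To our knowledge, such a bound was previously unknown even for cyclic groups of prime order.

Pratt's reductions pass through a quantity $\Val(\Z_n)$, the largest number of solutions to $a+b+c=0$ in an equilateral trapezoid-free triple of subsets of $\Z_n$ (Definition~\ref{def:val}). His weakest conjecture is that $\Val(\Z_n)\le n^{1+o(1)}$ \cite[Conjecture 4.1]{Pra24}. The constructions of \cite{PZ24,Bek24} do not refute it, and it would imply the conclusions of both of his main theorems \cite[Theorems 4.4 and 4.7]{Pra24}. Our second, much easier, result shows that this route is also closed.

\begin{theorem}\label{thm:val}
We have $\Val(\Z_n)\ge n^{\gamma-o(1)}$, where $\gamma=\log(27\cdot 11^3/4)/\log(13^3)>1.183$.
\end{theorem}

We do not rule out obtaining $\omega=2$ from general STPP constructions in abelian groups; see Question~\ref{q:stpp}.

\subsection{Paper overview}

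Section~\ref{sec:bg} collects the facts we need about the SDPP and about entropy. Our basic operation is taking conditionally independent copies of random variables. This device is used in additive combinatorics, in its counting form, in work such as that of Katz and Tao \cite{KT99}, and in information theory by Zhang and Yeung \cite{ZY98}. We also use a non-Shannon inequality of Makarychev, Makarychev, Romashchenko, and Vereshchagin \cite{MMRV02}.

In Section~\ref{sec:split} we regard each pair as a way of splitting an element $z\in A_j+B_j$ into two components $a_j(z)+b_j(z)$. For intuition only, one may picture $z$ as a vector, and the two components as its restrictions to complementary halves of the coordinates. We show that the entropies in a nearly optimal family agree with this picture. Two typical splittings cut $z$ into four equal quarters (Proposition~\ref{prop:generic}). Under an additional independence condition, $r$ splittings cut it into the $2^r$ cells of a Venn diagram, and the cell common to all the first components has size at most about $1/(r+1)$ (Proposition~\ref{prop:many}).

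In Section~\ref{sec:proof} we construct $r$ random splittings that satisfy these conditions, but whose common cell has size at least about $1/16$, however large $r$ is. This contradiction proves Theorem~\ref{thm:main}. Section~\ref{sec:val}, which can be read on its own, proves Theorem~\ref{thm:val}.

\section{Background}\label{sec:bg}

If $(A_i,B_i)_i$ and $(A'_k,B'_k)_k$ have the SDPP in $G$ and $G'$, then $(A_i\times A'_k,B_i\times B'_k)_{i,k}$ has it in $G\times G'$ \cite[Lemma 4.2]{CKSU05}. We also need the standard packing bounds.

\begin{proposition}\label{prop:pack}
In an SDPP family of nonempty sets, $|A_i||B_i|\le|G|$ for all $i$, $\sum_i|A_i|\le |G|$, and $\sum_i|B_i|\le|G|$.
\end{proposition}
\begin{proof}
The first bound follows from condition 1 of Definition~\ref{def:sdpp}. If $a\in A_i\cap A_k$ and $b\in B_k$, then $a+b$ lies in both $A_i+B_k$ and $A_k+B_k$, so $i=k$. Hence the $A_i$ are disjoint. The same holds for the $B_i$ by symmetry.
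\end{proof}

\subsection{Two entropy inequalities}

All random variables take finitely many values. We write $H$ for entropy and $I$ for mutual information, and we use the chain rule and the nonnegativity of conditional mutual information freely. A \emph{copy of $X$ over $Y$} is a new variable $X'$ such that $(X',Y)$ has the law of $(X,Y)$, and such that $X'$ is conditionally independent, given $Y$, of all variables defined before it. Set
\[\Delta(X,U,R)=I(X;U\mid R)+I(X;R\mid U)+I(U;R\mid X).\]
This expression is symmetric in its three arguments.

The first inequality below is from \cite{MMRV02} and extends that of \cite{ZY98}. The second is a variant obtained by the same method. We prove both for completeness.

\begin{proposition}\label{prop:entropy}
Let $X,U,R,V,V',Y$ be jointly distributed, and let $\Delta=\Delta(X,U,R)$.
\begin{enumerate}
\item $I(X;U)\le I(X;U\mid V)+I(X;U\mid V')+I(V;V')+\Delta$.
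\item If $X$ and $Y$ are functions of $(U,V)$, then
\[I(U;V\mid X,Y)\le I(U;V\mid X)+I(U;V\mid Y)+2\Delta.\]
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\delta_0=I(X;U\mid R)$, $\delta_1=I(X;R\mid U)$, and $\delta_2=I(U;R\mid X)$. The statements involve $R$ only through the law of $(X,U,R)$, so we may replace $R$ by a copy of it over $(X,U)$. Writing $W=(X,U,V,V',Y)$, we then have $I(R;W\mid U)=\delta_1$ and $I(R;W\mid X)=\delta_2$. Hence, for any functions $P,Q$ of $W$,
\begin{equation}\label{eq:markov}
I(R;P\mid U,Q)\le\delta_1,\qquad I(R;P\mid X,Q)\le\delta_2.
\end{equation}

For part 1, we use the identity
\[I(R;X,U\mid V)=I(X;U\mid V)-I(X;U\mid R,V)+I(R;X\mid U,V)+I(R;U\mid X,V).\]
Its unconditional version shows that $\rho:=I(R;W)=I(R;X,U)$ equals $I(X;U)-\delta_0+\delta_1+\delta_2$. Together with \eqref{eq:markov}, it also gives
\[I(R;V)=\rho-I(R;X,U\mid V)\ge\rho-I(X;U\mid V)-\delta_1-\delta_2,\]
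and likewise for $V'$. Part 1 follows on substituting these bounds into
\[I(V;V')\ge I(R;V)+I(R;V')-I(R;V,V')\ge I(R;V)+I(R;V')-\rho.\]

For part 2, the chain rule and \eqref{eq:markov} give
\begin{align*}
I(U;V\mid X,Y)&\le I(U;V\mid X,Y,R)+\delta_2\\
&\le I(U;V\mid Y,R)+H(X\mid V,R)+\delta_2\\
&\le I(U;V\mid Y)+\delta_1+H(X\mid V,R)+\delta_2.
\end{align*}
Since $X$ is a function of $(U,V)$,
\begin{align*}
H(X\mid V,R)=I(X;U\mid V,R)&\le I(X,V;U\mid R)\\
&=\delta_0+I(U;V\mid X,R)\le\delta_0+I(U;V\mid X)+\delta_1.
\end{align*}
The total error is $\delta_0+2\delta_1+\delta_2\le2\Delta$.
\end{proof}

By averaging, both inequalities remain true when every term is conditioned on one further variable.

\section{The entropy of splittings}\label{sec:split}

We first put a hypothetical counterexample to Theorem~\ref{thm:main} into a regular form, in which the two sets of any one pair can be exchanged.

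\begin{definition}\label{def:system}
Let $\varepsilon>0$. An \emph{$\varepsilon$-system} consists of an abelian group $G$ of order $N\ge2^{1/\varepsilon}$, a set $J$ with an involution $j\mapsto\bar j$, and sets $A_j,B_j\subseteq G$ for $j\in J$ with $A_{\bar j}=B_j$, such that:
\begin{enumerate}
\item $N^{1/2-\varepsilon}\le|J|\le N^{1/2+\varepsilon}$, and $|A_j|,|B_j|\le N^{1/2+\varepsilon}$ for all $j$.
\item Each set $D_j:=A_j+B_j$ has size $|A_j||B_j|\ge N^{1-\varepsilon}$. Thus each $z\in D_j$ can be written uniquely as $a_j(z)+b_j(z)$ with $a_j(z)\in A_j$ and $b_j(z)\in B_j$.
\item For each $l\in J$ and $g\in G$, there are at most two $j\in J$ such that $g=a_j(z)-b_l(z)$ for some $z\in D_j\cap D_l$.
\end{enumerate}
\end{definition}

We refer to replacing $j$ by $\bar j$ as \emph{flipping} $j$. This preserves $D_j$ and exchanges $a_j$ with $b_j$.

\begin{proposition}\label{prop:reduce}
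Let $c>0$. If some SDPP family satisfies $\sum_i(|A_i||B_i|)^{1+c}>|G|^{3/2}$, then a $2c$-system exists.
\end{proposition}
\begin{proof}
Discard the pairs containing an empty set, and let $n$ pairs remain. Proposition~\ref{prop:pack} shows that $|G|>1$. In the $k$th power of the family, the ratio between the two sides of the assumed inequality grows exponentially with $k$, whereas the pair of sizes $(|A|,|B|)$ takes at most $(k+1)^n$ values. So for large $k$ we find an SDPP family of $n'$ pairs, all of the same sizes $(\alpha,\beta)$, in a group of order $N=|G|^k$, with
\[n'(\alpha\beta)^{1+c}\ge N^{3/2}\qquad\text{and}\qquad N^c\ge2.\]
By Proposition~\ref{prop:pack}, each of $\alpha\beta$, $n'\alpha$, $n'\beta$ is at most $N$. It follows that $n'\ge N^{1/2-c}$, and so $\alpha,\beta\le N^{1/2+c}$. Also $n'\le N/\sqrt{\alpha\beta}$, so $(\alpha\beta)^{1/2+c}\ge N^{1/2}$. This gives $\alpha\beta\ge N^{1-2c}$ and $n'\le N^{1/2+c}$.

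Let $J$ index these $n'$ pairs together with the $n'$ reversed pairs, and let the involution be reversal. Conditions 1 and 2 of Definition~\ref{def:system} hold with $\varepsilon=2c$. For condition 3, suppose that
\[a_j(z)-b_l(z)=a_{j'}(z')-b_l(z'),\qquad z\in D_j\cap D_l,\quad z'\in D_{j'}\cap D_l.\]
The right side equals $a_l(z')-b_{j'}(z')$, and therefore
\[a_j(z)+b_{j'}(z')=a_l(z')+b_l(z)\in D_l.\]
If $j$ and $j'$ are both original or both reversed, the SDPP forces $j=j'$. So at most one index of each kind occurs.
\end{proof}

\paragraph{Conventions.}
In the rest of this section and in Section~\ref{sec:proof}, we suppose for contradiction that there is a sequence of $\varepsilon$-systems with $\varepsilon\to0$. All random variables depend on the member of the sequence, and \emph{entropies are taken to base $N$}. We write $x\lesssim y$ for $x\le y+o(1)$, and $x\approx y$ for $x=y+o(1)$. Subscripts denote conditioning on random indices: for example, $H_{jl}(X\mid Y)=H(X\mid Y,j,l)$, and similarly for $I$ and $\Delta$. When the point $z$ is clear, we abbreviate $a_j(z),b_j(z)$ to $a_j,b_j$.

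A random element of $G$ has entropy at most $1$. For a random index $j$ and a random $z\in D_j$, each of $H(j)$, $H_j(a_j)$, $H_j(b_j)$ is $\lesssim1/2$. We use these bounds without comment.

\subsection{Two splittings}

Condition 3 of Definition~\ref{def:system} enters the argument only through the following proposition.

\begin{proposition}\label{prop:basic}
Let $(z,j,l)$ be any random triple with $z\in D_j\cap D_l$, and let $q=a_j-b_l=a_l-b_j$. Then
\begin{align}
H_{jl}(q)&\lesssim 1-H(j\mid l),\label{eq:q1}\\
H_{jl}(a_j,b_l)+H_{jl}(b_j,a_l)&\le H_{jl}(q)+H_{jl}(a_j)+H_{jl}(b_j).\label{eq:q2}
\end{align}
\end{proposition}
\begin{proof}
Given $l$ and $q$, there are at most two possibilities for $j$. Hence $H(j,q\mid l)\le1+\log_N2$, which gives \eqref{eq:q1}.

Let $z'$ be a copy of $z$ over $(j,l,q)$. The pairs $(a_j(z),b_l(z))$ and $(b_j(z'),a_l(z'))$ each determine $q$, and they are conditionally independent given $(j,l,q)$. Their joint entropy given $(j,l)$ is therefore $H_{jl}(a_j,b_l)+H_{jl}(b_j,a_l)-H_{jl}(q)$. On the other hand,
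\[a_j(z)+b_j(z')=a_l(z')+b_l(z).\]
Representations in $A_l+B_l$ are unique, so $a_j(z)$ and $b_j(z')$ determine all four elements once $l$ is known. The same joint entropy is thus at most $H_{jl}(a_j)+H_{jl}(b_j)$.
\end{proof}

Every such triple has $H(z,j,l)\lesssim2$. We call it \emph{generic} if $H(z,j,l)\approx2$. Flipping either index preserves genericity.

\begin{proposition}\label{prop:generic}
Let $(z,j,l)$ be generic. Let $X\in\{a_j,b_j\}$, $U\in\{a_l,b_l\}$, and $R=z-X-U$. Conditioned on $(j,l)$, each of $X,U,R$ has entropy $\approx1/2$, any two have joint entropy $\approx3/4$, and all three have joint entropy $\approx 1$. In particular,
\[\Delta_{jl}(X,U,R)\approx0\qquad\text{and}\qquad I_{jl}(a_j;b_j)\approx I_{jl}(a_l;b_l)\approx0.\]
\end{proposition}
\begin{proof}
Genericity gives $H(j\mid l)\approx1/2$ and $H_{jl}(z)\approx1$. Since $z=a_j+b_j=a_l+b_l$, each of the four components has conditional entropy $\approx1/2$. By Proposition~\ref{prop:basic},
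\begin{equation}\label{eq:diag}
H_{jl}(a_j,b_l)+H_{jl}(b_j,a_l)\lesssim H_{jl}(q)+1\lesssim3/2.
\end{equation}
By submodularity,
\begin{align*}
H_{jl}(b_j,b_l)+H_{jl}(b_j,a_l)&\ge H_{jl}(b_j)+H_{jl}(z)\approx3/2,\\
H_{jl}(b_j,b_l)+H_{jl}(a_j,b_l)&\ge H_{jl}(b_l)+H_{jl}(z)\approx3/2.
\end{align*}
Adding these and using \eqref{eq:diag}, we get $H_{jl}(b_j,b_l)\gtrsim3/4$. By flipping, $H_{jl}(X,U)\gtrsim3/4$ for all four choices of $X$ and $U$. Now \eqref{eq:diag} forces
\[H_{jl}(a_j,b_l)\approx H_{jl}(b_j,a_l)\approx3/4,\qquad H_{jl}(q)\approx1/2.\]
As $q=z-b_j-b_l$, flipping again gives $H_{jl}(X,U)\approx3/4$ and $H_{jl}(R)\approx1/2$ for all four choices.

Finally, $(X,R)$ carries the same information as $(X,z-U)$, and $(U,R)$ the same as $(z-X,U)$. Both are among the four pairs just considered. Given $(j,l)$, the triple $(X,U,R)$ carries the same information as $z$.
\end{proof}

Next we consider two points whose second components agree in two splittings. The following bound does not assume genericity, and we will use its equality case to \emph{prove} that certain triples are generic.

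\begin{proposition}\label{prop:twopoints}
Let $(z,z',j,l)$ be random, with $z,z'\in D_j\cap D_l$, $b_j(z)=b_j(z')$, and $b_l(z)=b_l(z')$. Then
\[H(z,z',j,l)\lesssim9/4.\]
If $H(z,z',j,l)\approx9/4$, then $(z,j,l)$ and $(z',j,l)$ are generic, and
\[H_{jl}\big(b_j(z)\mid a_j(z),a_j(z')\big)\approx1/2.\]
\end{proposition}
\begin{proof}
Put $\iota=2-H(z,j,l)$ and $\iota'=2-H(z',j,l)$, so that $\iota,\iota'\gtrsim0$. Components without an argument refer to $z$. The quantity $H_{jl}(z\mid b_j,b_l)$ is at most $H_{jl}(a_j\mid b_l)$, and also at most $H_{jl}(a_l\mid b_j)$. Using \eqref{eq:q2} and then \eqref{eq:q1}, we obtain
\begin{align*}
2H_{jl}(z\mid b_j,b_l)&\le H_{jl}(a_j,b_l)+H_{jl}(b_j,a_l)-H_{jl}(b_j)-H_{jl}(b_l)\\
&\le H_{jl}(q)+H_{jl}(a_j)-H_{jl}(b_l)\\
&\le H_{jl}(q)+H_{jl}(a_j)+H_{jl}(a_l)-H_{jl}(z)\\
&\lesssim2-H(j\mid l)-H_{jl}(z)=\iota+H(l)\lesssim\iota+1/2.
\end{align*}
Since $(z',j,l)$ determines $b_j$ and $b_l$,
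\[H(z,z',j,l)\le H(z',j,l)+H_{jl}(z\mid b_j,b_l)\lesssim9/4-\iota'+\iota/2.\]
Exchanging $z$ and $z'$ and averaging the two bounds gives
\[H(z,z',j,l)\lesssim9/4-(\iota+\iota')/4.\]
This proves the upper bound, and shows that both triples are generic in the equality case.

Assume now that we are in that case. Put $a_j'=a_j(z')$ and
\[p=b_j-b_l=z-a_j-b_l=z'-a_j'-b_l.\]
Proposition~\ref{prop:generic} applies to both $(a_j,b_l,p)$ and $(a_j',b_l,p)$. It gives $I_{jl}(b_l;p)\approx1/4$ and
\[I_{jl}(b_l;p\mid a_j)\approx I_{jl}(b_l;p\mid a_j')\approx\Delta_{jl}(b_l,p,a_j)\approx0.\]
Part 1 of Proposition~\ref{prop:entropy}, with $(X,U,R,V,V')=(b_l,p,a_j,a_j,a_j')$, now yields $I_{jl}(a_j;a_j')\gtrsim1/4$. Hence $H_{jl}(a_j,a_j')\lesssim3/4$. Since $H_{jl}(b_j,a_j,a_j')=H_{jl}(z,z')\approx5/4$, we conclude that $H_{jl}(b_j\mid a_j,a_j')\gtrsim1/2$. The reverse inequality is automatic.
\end{proof}

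\subsection{Many splittings}

In the next proposition, the indices are not assumed to be close to jointly independent.

\begin{proposition}\label{prop:many}
Fix $r\ge2$. Let $\bj=(j_1,\ldots,j_r)$ and $z\in D_{j_1}\cap\cdots\cap D_{j_r}$ be random, and write $a_s=a_{j_s}(z)$ and $b_s=b_{j_s}(z)$. Suppose that $(z,j_s,j_t)$ is generic for all $s\ne t$, and that
\begin{equation}\label{eq:hyp}
H_{\bj}(z\mid a_s)\gtrsim1/2\qquad\text{for all }s.
\end{equation}
Then the following hold.
\begin{enumerate}
\item For every $t$, and every tuple $Y$ of variables chosen from $\{a_s,b_s:s\ne t\}$,
\[H_{\bj}(z\mid Y)\approx H_{\bj}(z\mid Y,a_t)+H_{\bj}(z\mid Y,b_t).\]
\item $H_{\bj}(b_1,\ldots,b_r)\gtrsim r/(r+1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first check that the conditional independence relations of Proposition~\ref{prop:generic} survive conditioning on all of $\bj$. Let $s\ne t$, let $u\in\{s,t\}$, and let $F$ be any function of $(z,j_s,j_t)$. Then
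\begin{align}
I_{\bj}(a_u;b_u\mid F)&\le I_{j_sj_t}(a_u;b_u\mid F)+I_{j_sj_t}(\bj;b_u\mid a_u,F)\notag\\
&\le I_{j_sj_t}(a_u;b_u\mid F)+I_{j_sj_t}(\bj;z\mid a_u)\notag\\
&\lesssim I_{j_sj_t}(a_u;b_u\mid F).\label{eq:transfer}
\end{align}
The last step uses $H_{j_sj_t}(z\mid a_u)\lesssim1/2$ and \eqref{eq:hyp}. Taking $F$ constant gives $I_{\bj}(a_t;b_t)\approx0$.

Next let $X\in\{a_s,b_s\}$ and $R=z-X-a_t$. Then $R+X=b_t$, and $R+a_t$ is the member of $\{a_s,b_s\}$ other than $X$. So, conditioned on either $(j_s,j_t)$ or $\bj$,
\[\Delta(X,a_t,R)=I(a_s;b_s\mid R)+I(a_s;b_s\mid a_t)+I(a_t;b_t\mid X).\]
By \eqref{eq:transfer} and Proposition~\ref{prop:generic}, we get $\Delta_{\bj}(X,a_t,R)\approx0$, and in particular $I_{\bj}(a_t;b_t\mid X)\approx0$. Part 2 of Proposition~\ref{prop:entropy}, with $(U,V)=(a_t,b_t)$, gives
\[I_{\bj}(a_t;b_t\mid X,Y)\lesssim I_{\bj}(a_t;b_t\mid Y)\]
for every function $Y$ of $(z,\bj)$. By induction on the length of $Y$, we have $I_{\bj}(a_t;b_t\mid Y)\approx0$ for every tuple $Y$ as in part 1. This mutual information is exactly the difference between the two sides in part 1.

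For part 2, define for each $S\subseteq[r]$ the nonnegative weight
\[\mu(S)=H_{\bj}\big(z\mid(a_s)_{s\in S},(b_s)_{s\notin S}\big).\]
Applying part 1 a bounded number of times shows that, for $s\ne t$,
\begin{gather*}
\sum_S\mu(S)\approx H_{\bj}(z),\qquad\sum_{S\ni s}\mu(S)\approx H_{\bj}(z\mid a_s)\approx1/2,\\
\sum_{S\ni s,t}\mu(S)\approx H_{\bj}(z\mid a_s,a_t)\le H_{j_sj_t}(z\mid a_s,a_t)\approx1/4.
\end{gather*}
Thus $\sum_S\mu(S)|S|\approx r/2$ and $\sum_S\mu(S)|S|^2\lesssim r/2+r(r-1)/4=r(r+1)/4$. By Cauchy--Schwarz,
\[H_{\bj}(b_1,\ldots,b_r)=H_{\bj}(z)-\mu(\emptyset)\approx\sum_{S\ne\emptyset}\mu(S)\gtrsim\frac{(r/2)^2}{r(r+1)/4}=\frac r{r+1}.\qedhere\]
\end{proof}

\section{A barrier for SDPP constructions}\label{sec:proof}

We keep the conventions of Section~\ref{sec:split}. To contradict Proposition~\ref{prop:many}, we construct three points $y,z,z'$ with the same second component in a random splitting $j$. The pair $(z,z')$ will lead to the equality case of Proposition~\ref{prop:twopoints}. The point $y$ will be far from determined by this pair, and yet will reveal almost nothing more about $j$.

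\begin{proposition}\label{prop:three}
There is a random tuple $(y,z,z',j)$, with $y,z,z'\in D_j$ and $b_j(y)=b_j(z)=b_j(z')$, such that
\begin{enumerate}
\item $H(z,z')+2H(j\mid z,z')\gtrsim9/4$,
\item $I(y;j\mid z,z')\approx0$,
\item $H(y\mid z,z')\gtrsim1/16$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $j$ uniformly from $J$, and then $y$ uniformly from $D_j$, so that $H(y,j)\approx3/2$. Let $l$ and $m$ be successive copies of $j$ over $y$. The law of $(y,j,l,m)$ is unchanged if we permute the indices or flip any one of them. Moreover,
\[H(y,j,l,m)=3H(y,j)-2H(y)\gtrsim5/2.\]
It follows that $y$ forms a generic triple with any two of the indices, that $H_{jlm}(y)\approx1$, and that $H_{jl}(m\mid y)\approx1/2$. In particular \eqref{eq:hyp} holds, so Proposition~\ref{prop:many} applies to $y$ and $(j,l,m)$.

To \emph{resample} a point while \emph{keeping} some of its components will mean to take a copy of the point over $(j,l,m)$ and those components. The new point has the same joint law with $(j,l,m)$ as the old one, and the same values of the kept components.

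Obtain $z$ by resampling $y$ while keeping $b_j,b_l,b_m$. Obtain $z'$ by resampling $y$ while keeping $b_j,b_l,a_m$. All three points have the same $b_j$ and the same $b_l$, and
\begin{equation}\label{eq:mix}
y=a_m(z')+b_m(z).
\end{equation}
Let $h=H_{jlm}(y\mid b_j,b_l,b_m)$, where the components are those of $y$. By construction and the symmetry under flipping $m$, we have $H_{jlm}(z\mid y)=H_{jlm}(z'\mid y)=h$. Part 1 of Proposition~\ref{prop:many} and Proposition~\ref{prop:generic} give
\begin{equation}\label{eq:h}
2h\approx H_{jlm}(y\mid b_j,b_l)\ge H_{jlm}(y)-H_{jl}(b_j,b_l)\approx1/4.
\end{equation}
By \eqref{eq:mix},
\[H(z,z',j,l,m)=H(y,z,z',j,l,m)=H(y,j,l,m)+2h\gtrsim11/4.\]
But $H(m)\lesssim1/2$, and $H(z,z',j,l)\lesssim9/4$ by Proposition~\ref{prop:twopoints}. Therefore
\begin{equation}\label{eq:tight}
H(z,z',j,l)\approx9/4\qquad\text{and}\qquad I(m;z,z',j,l)\approx0.
\end{equation}
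The first relation implies part 1, by subadditivity and the symmetry between $j$ and $l$. The second implies part 2, because \eqref{eq:mix} gives $I(y;j\mid z,z')\le I(m;j\mid z,z')$.

For part 3, put $\theta=I_{jl}(m;z\mid y)$, so that $H_{jl}(z\mid y)=h+\theta$. By \eqref{eq:tight},
\[H(y\mid z,z')\ge I_{jl}(m;y\mid z,z')=I_{jl}(m;y,z,z')-I_{jl}(m;z,z')\gtrsim\theta.\]
It remains to show that $\theta\gtrsim1/16$.

Starting from $y_0=y$, form $y_1,y_2,y_3,y_4$ by resampling the previous point while keeping, in turn,
\[(b_j,b_l,b_m),\qquad(b_j,a_l,b_m),\qquad(a_j,b_l,b_m),\qquad(a_j,a_l,b_m).\]
Up to flipping $j$ or $l$ or both, each tuple $(y_{i-1},y_i,j,l,m)$ has the law of $(y,z,j,l,m)$. Hence
\[H_{jlm}(y_i\mid y_{i-1})=h,\qquad H_{jl}(y_i\mid y_{i-1})=h+\theta.\]
Given $(j,l,m)$, the points $y_i$ form a Markov chain. The whole chain is determined by its endpoints and $(j,l)$, since
\[y_2=a_j(y_4)+b_j(y_0),\qquad y_1=a_l(y_2)+b_l(y_0),\qquad y_3=a_l(y_4)+b_l(y_2).\]
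Consequently $H_{jlm}(y_4\mid y_0)=4h$. The chain rule also gives $H_{jl}(y_4\mid y_0)\le4(h+\theta)$, so $I_{jl}(m;y_4\mid y_0)\le4\theta$. Using \eqref{eq:h}, we deduce that
\begin{align*}
H(y_0,y_4,m)&\ge H(y_0,m)+4h\gtrsim2,\\
H(m\mid y_0,y_4)&\ge H_{jl}(m\mid y_0)-4\theta\gtrsim1/2-4\theta.
\end{align*}
Let $m'$ be a copy of $m$ over $(y_0,y_4)$. Every step kept $b_m$, so $b_m(y_0)=b_m(y_4)$, and the same is then true of $m'$. Proposition~\ref{prop:twopoints} applies to $(y_0,y_4,m,m')$ and gives
\[9/4\gtrsim H(y_0,y_4,m,m')=H(y_0,y_4,m)+H(m\mid y_0,y_4)\gtrsim5/2-4\theta.\]
Thus $\theta\gtrsim1/16$.
\end{proof}

\begin{theorem}\label{thm:nosystem}
There is an absolute constant $\varepsilon_0>0$ such that no $\varepsilon$-system with $\varepsilon\le\varepsilon_0$ exists.
\end{theorem}
\begin{proof}
Otherwise there is a sequence of systems with $\varepsilon\to0$, and all of the preceding propositions apply. Take $(y,z,z',j)$ from Proposition~\ref{prop:three}. Let $r=16$, and let $\bj=(j_1,\ldots,j_r)$ consist of successive copies of $j$ over $(y,z,z')$. Write
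\[a_s=a_{j_s}(z),\qquad a_s'=a_{j_s}(z'),\qquad b_s=b_{j_s}(y)=b_{j_s}(z)=b_{j_s}(z').\]
Put $\eta=H(j\mid y,z,z')$. By part 2 of Proposition~\ref{prop:three}, $\eta\approx H(j\mid z,z')$.

We verify the hypotheses of Proposition~\ref{prop:many} for $z$ and $\bj$. For $s\ne t$, part 1 of Proposition~\ref{prop:three} gives
\[H(z,z',j_s,j_t)\ge H(z,z')+H(j_s,j_t\mid y,z,z')=H(z,z')+2\eta\gtrsim9/4.\]
By Proposition~\ref{prop:twopoints}, the triple $(z,j_s,j_t)$ is generic, and
\[H(b_s\mid E_s,j_t)\approx1/2,\qquad\text{where }E_s=(j_s,a_s,a_s').\]
Since $H(b_s\mid E_s)\lesssim1/2$, we get $H(b_s\mid E_s)\approx1/2$ and $I(b_s;j_t\mid E_s)\approx0$. As $(E_s,b_s)$ determines $(z,z')$, it follows that
\[H(j_t\mid E_s)\approx H(j_t\mid E_s,b_s)\le H(j_t\mid z,z')\approx\eta.\]
Summing over $t\ne s$, and using that $(y,z,z',j_s)$ determines $(E_s,b_s)$, we find
\[H(\bj\mid E_s)\lesssim(r-1)\eta=H(\bj\mid y,z,z',j_s)\le H(\bj\mid E_s,b_s).\]
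So $I(b_s;\bj\mid E_s)\approx0$, and
\[H_{\bj}(z\mid a_s)\ge H(b_s\mid E_s,\bj)\approx H(b_s\mid E_s)\approx1/2.\]
This is \eqref{eq:hyp}. Part 2 of Proposition~\ref{prop:many} now gives $H_{\bj}(b_1,\ldots,b_r)\gtrsim16/17$.

On the other hand,
\[I(y;\bj\mid z,z')=H(\bj\mid z,z')-r\eta\le r\big(H(j\mid z,z')-\eta\big)\approx0,\]
so $H_{\bj}(y\mid z,z')\gtrsim1/16$ by part 3 of Proposition~\ref{prop:three}. Given $\bj$, the tuple $(b_1,\ldots,b_r)$ is a function of $y$, and it is also a function of $z$. Hence
\begin{align*}
1\ge H_{\bj}(y)&=H_{\bj}(b_1,\ldots,b_r)+H_{\bj}(y\mid b_1,\ldots,b_r)\\
&\ge H_{\bj}(b_1,\ldots,b_r)+H_{\bj}(y\mid z,z')\gtrsim\frac{16}{17}+\frac1{16}=1+\frac1{272},
\end{align*}
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:reduce} and Theorem~\ref{thm:nosystem}, the stated inequality holds with $c=\varepsilon_0/2$. For families as in Conjecture~\ref{conj:two} it would read $n^{3+2c-o(1)}\le n^{3+o(1)}$, which is impossible. It also shows that \eqref{eq:cksu} remains true, for every SDPP family, when $\omega$ is replaced by any number in $[2,2+2c]$. So \eqref{eq:cksu} excludes none of these values.
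\end{proof}

\begin{remark}
The proof uses a bounded number of linear entropy inequalities and one application of Cauchy--Schwarz. Every $o(1)$ error that arises in it is therefore $O(\varepsilon)$, and $c$ is effective. We have not computed it, and the value this argument gives will be very small.
\end{remark}

\section{A lower bound on $\Val(\Z_n)$}\label{sec:val}

We recall Pratt's definition in its hypergraph form.

\begin{definition}[{\cite[Definition 3.2]{Pra24}}]\label{def:val}
Given $A,B,C\subseteq G$, form the tripartite hypergraph with parts $A,B,C$ whose edges are the solutions to $a+b+c=0$. Two vertices are \emph{neighbors} if some edge contains both. The triple $(A,B,C)$ is \emph{equilateral trapezoid-free} if no two vertices in different parts have more than one common neighbor in the remaining part. The largest number of edges arising from such a triple is $\Val(G)$.
\end{definition}

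We use the following result of Coppersmith and Winograd \cite[Section 6]{CW90}; see also the account in \cite[Section 3]{Kle16}.

\begin{proposition}\label{prop:cw}
There is a family $\mathcal P$ of $(27/4)^{k-o(k)}$ ordered partitions $P=(P_1,P_2,P_3)$ of $[3k]$ into sets of size $k$ with the following property: if $P,Q,R\in\mathcal P$ and $P_1,Q_2,R_3$ are pairwise disjoint, then $P=Q=R$.
\end{proposition}

The sets below are modeled on the construction of \cite[Section 6]{CW90} and its group--theoretic version in \cite{CKSU05}. Pratt moves constructions of this kind into a cyclic group by tripling the base, which loses a factor of $3$ per digit. We avoid this loss by the familiar device of fixing digit sums, which rules out carries at only polynomial cost.

\begin{proof}[Proof of Theorem~\ref{thm:val}]
Let $k$ be the largest integer with $3\cdot13^{3k}\le n$, and put $M=13^{3k}$. Write integers in $[0,M)$ in base $13$, with digit positions indexed by $[3k]$. For a $k$-element set $S\subseteq[3k]$, let $V(S)$ consist of the integers whose digits lie in $\{1,\ldots,11\}$ on $S$, vanish off $S$, and sum to $6k$. The sum of $k$ independent uniform elements of $\{1,\ldots,11\}$ has mode $6k$, so $|V(S)|\ge11^k/(10k+1)$. Replacing each nonzero digit $d$ by $12-d$ defines an involution $v\mapsto v^*$ of $V(S)$.

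For $P\in\mathcal P$, with each $v_i$ ranging over $V(P_i)$, define
\[A_P=\{v_2+v_3^*\},\qquad B_P=\{v_3+v_1^*\},\qquad C_P=\{v_1+v_2^*\}.\]
Elements of these sets have digit sum $12k$, and their zero digits occupy exactly $P_1$, $P_2$, and $P_3$, respectively. Proposition~\ref{prop:cw} implies that each $P_i$ determines $P$. So the sets $A_P$ are pairwise disjoint, as are the $B_P$ and the $C_P$. Let $A,B,C$ be the three unions.

Suppose that $a\in A_P$, $b\in B_Q$, $c\in C_R$, and $a+b+c=M-1$. The digit sums on the left total $36k$, which is the digit sum of $M-1$. Carrying strictly decreases the total digit sum, so no carry occurs, and the three digits in each position add up to $12$. No digit exceeds $11$, so at most one of the three is zero. Thus $P_1,Q_2,R_3$ are pairwise disjoint, and $P=Q=R$. Comparing digits, we see that the solutions are exactly
\[(a,b,c)=(v_2+v_3^*,\ v_3+v_1^*,\ v_1+v_2^*),\qquad P\in\mathcal P,\quad v_i\in V(P_i).\]
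A vertex of $A$ specifies $(P,v_2,v_3)$, and a vertex of $B$ specifies $(P',v_3',v_1')$. They have a common neighbor in $C$ only if $P=P'$, and that neighbor must then be $v_1'+v_2^*$. The other two cases are symmetric.

Since $n\ge3M$, the equation $a+b+c=M-1$ is equivalent to its reduction modulo $n$. Hence $(A,B,C-(M-1))$ is equilateral trapezoid-free in $\Z_n$, and
\[\Val(\Z_n)\ge|\mathcal P|\left(\frac{11^k}{10k+1}\right)^3=\left(\frac{27\cdot11^3}{4}\right)^{k-o(k)}=n^{\gamma-o(1)}.\qedhere\]
\end{proof}

So the barrier for general STPP constructions proposed in \cite[Theorem 4.4]{Pra24} cannot be established through the bound $\Val(\Z_n)\le n^{1+o(1)}$. Our proof of Theorem~\ref{thm:main} does not establish it either. That proof relies on the sumsets $A_j+B_j$ overlapping heavily, whereas the corresponding sets in an STPP construction are disjoint. The following remains open.

\begin{question}\label{q:stpp}
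Is there an absolute constant $c>0$ such that no STPP construction in a finite abelian group proves $\omega<2+c$?
\end{question}

\end{document}
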